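\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem*{open}{Open problem}

\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\gi}{\operatorname{girth}}
\newcommand{\di}{\operatorname{diam}}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title{Non-exact groups with the Akemann--Ostrand property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated group defined by a possibly infinite family of finite graphs satisfying the $Gr'(1/24)$--small cancellation condition has Ozawa's property (S), and hence the Akemann--Ostrand property. It follows that neither property implies exactness. The resulting examples include groups containing expanders and non-exact groups with the Haagerup property. In particular, exactness cannot be dropped from the definition of a bi-exact group. The main step is a quadratic bound on the number of relators used, near their midpoints, by geodesics with nearby endpoints.
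\end{abstract}

\maketitle

\section{Introduction}

This paper has two purposes: to establish the Akemann--Ostrand property for infinitely presented graphical small cancellation groups, and to settle the question of whether this property forces a group to be exact.

Let $G$ be a countable group, with left and right regular representations $\lambda$ and $\rho$. The group has the \emph{Akemann--Ostrand property}, or (AO), if the $*$--homomorphism
\[
C^*_\lambda(G)\odot C^*_\rho(G)\longrightarrow \mathbb B(\ell^2G)/\mathbb K(\ell^2G),\qquad u\otimes v\longmapsto uv+\mathbb K(\ell^2G),
\]
is continuous for the minimal tensor norm. Akemann and Ostrand \cite{AkOs} discovered this for free groups. Skandalis \cite{Sk} proved it for discrete subgroups of rank one Lie groups and used it to exhibit $C^*$--algebras which are not $K$--nuclear. Higson and Guentner \cite{HG} proved it for hyperbolic groups. It is also the main hypothesis in Ozawa's solidity theorem \cite{Oz-solid}.

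The usual way of proving (AO) is geometric. Following \cite{BDV}, we say that $G$ has \emph{property} (S) if there is a map $\mu\colon G\to\Prob(G)$ such that
\begin{equation}\label{e:S}
\lim_{g\to\infty}\|\mu(agb)-a\mu(g)\|_1=0\qquad\text{for all }a,b\in G.
\end{equation}
Property (S) implies (AO). A group is \emph{bi-exact}, or belongs to Ozawa's class $\mathcal S$, if it has property (S) and is, in addition, exact; see \cite{Oz-Kurosh} and \cite[Chapter 15]{BO}. Recall that exactness is equivalent to Yu's Property A and implies coarse embeddability into a Hilbert space \cite{Oz-exact,HR,Yu}. Bi-exact groups include amenable groups, hyperbolic groups, $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ \cite{Oz-ex} and, by a theorem of Oyakawa \cite{Oy}, finitely generated groups satisfying the classical $C'(1/33)$--condition.

Classical small cancellation groups have finite asymptotic dimension \cite{Sl}, so they are always exact. The situation changes when the defining relations are read on the cycles of arbitrary labeled graphs. Such \emph{graphical} presentations were used by Gromov \cite{Gro} to produce the first non-exact groups. Osajda \cite{Osa} later obtained non-exact groups from graphs satisfying the graphical analogue of the $C'(\lambda)$--condition. We show that property (S) persists in this setting.

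\begin{mthm}
Let $G$ be a finitely generated group defined by a family of finite connected labeled graphs satisfying the $Gr'(1/24)$--condition (see Definition~\ref{d:sc}). Then $G$ has property \textup{(S)}. In particular, $G$ has the Akemann--Ostrand property.
\end{mthm}

No assumption is made on the number of the graphs, their girths, their diameters or their automorphisms. The theorem follows from a quantitative statement: every pair of points of $G$ has a ``midpoint'', in the form of a probability measure, which barely moves when the points do.

\begin{thm}\label{t:mid}
Let $G$ be as in the Main Theorem, with the word metric $d$. There is a map $\mu\colon G\times G\to\Prob(G)$ such that $\mu(gx,gy)=g\mu(x,y)$ for all $g,x,y\in G$, and
\[
\|\mu(x,y)-\mu(x',y')\|_1\leqslant 40000\cdot\frac{\log(1+d(x,y))}{d(x,y)}
\]
whenever $d(x,y)\geqslant1000$, $d(x,x')\leqslant1$ and $d(y,y')\leqslant1$.
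\end{thm}

Our main application concerns the relation between (AO) and bi-exactness, for which we refer to \cite{AD,DP}. To our knowledge, all groups for which (AO) has been established in the literature are exact, and the following question has been left open:\smallskip

\noindent
\emph{Is a group with the Akemann--Ostrand property, or at least a group with property \textup{(S)}, necessarily exact?}\smallskip

The answer to both versions is negative.

\begin{thm}\label{t:nonexact}
There are finitely generated groups $G_1$ and $G_2$, both with property \textup{(S)} and the Akemann--Ostrand property, such that:
\begin{enumerate}
\item a Cayley graph of $G_1$ contains an isometrically embedded expander family, so that $G_1$ is not coarsely embeddable into a Hilbert space and is not exact;
\item $G_2$ has the Haagerup property and is not exact.
\end{enumerate}
In particular, the Akemann--Ostrand property does not imply bi-exactness.
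\end{thm}

The groups themselves are those of Osajda \cite{Osa}; the new assertion is that they have (S) and (AO). The closest earlier result is Oyakawa's theorem mentioned above, proved by constructing a proper array. It concerns relators which are cycles. In that case we recover it with a better constant (Corollary~\ref{c:classical}).

The difficulty in the graphical case is that a relator may have exponential growth. Hence the geodesics with endpoints near $x$ and $y$ can spread over a very large set, and we have no useful bound on the number of their vertices. We count relators instead. Take all geodesics whose endpoints are $k$--close to $x$ and $y$, with $k$ at most a small multiple of $d(x,y)$. We show that at most $d(x,y)^2$ relators have a long overlap with one of them near its middle. If there is no such relator, then all these geodesics share an edge. Averaging over $k$ gives Theorem~\ref{t:mid}.

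Averaging over a nested family of sets of geodesics is a familiar device from the proofs of boundary amenability of hyperbolic groups; see \cite{Kai} and \cite[Section 5.3]{BO}. Polynomial bounds on the number of relators along a geodesic were used by Arzhantseva and Dru\c tu \cite{ArDr} to prove Rapid Decay for classical small cancellation groups.

Our non-exact examples are infinitely presented, and the method does not seem to reach the following.

\begin{open}
Is there a finitely presented non-exact group with the Akemann--Ostrand property?
\end{open}

\noindent
{\bf Organisation.}
In \S~\ref{s:prelim}, we recall graphical presentations and their diagrams. In \S~\ref{s:quad}, we describe how a geodesic can bypass an edge of a nearby geodesic. In \S~\ref{s:mid}, we count relators and prove Theorem~\ref{t:mid}. The Main Theorem is derived in \S~\ref{s:AO}, and Theorem~\ref{t:nonexact} in \S~\ref{s:ex}. We comment on the hypotheses in \S~\ref{s:disc}.

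\section{Small cancellation presentations}\label{s:prelim}

\subsection{The $Gr'(\lambda)$--condition}
Let $S$ be a finite set. A \emph{labeling} of a graph assigns an element of $S\sqcup S^{-1}$ to every oriented edge, with opposite edges receiving inverse labels. It is \emph{reduced} if distinct oriented edges with a common origin have distinct labels. The length of a path $p$ is denoted by $|p|$.

Let $\Gamma=\bigsqcup_i\Gamma_i$ be a disjoint union of finite connected graphs, with a reduced labeling. It defines the group
\[
G(\Gamma)=\langle S\mid \text{labels of closed paths in }\Gamma\rangle .
\]
A path $p$ in $\Gamma$ is a \emph{piece} if there is a path $q$ in $\Gamma$ with the same label such that no label-preserving automorphism of $\Gamma$ takes $p$ to $q$.

\begin{de}[\cite{Gru}]\label{d:sc}
The graph $\Gamma$ satisfies the \emph{$Gr'(\lambda)$--condition} if $|p|<\lambda|c|$ whenever a piece $p$ is a subpath of a simple closed path $c$.
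\end{de}

\emph{Until the end of Section~\ref{s:AO}, we assume that $\Gamma$ satisfies the $Gr'(1/24)$--condition.} We put $G=G(\Gamma)$ and let $X$ be the Cayley graph of $G$ with respect to $S$, with the path metric $d$ on its vertices. A \emph{geodesic} is a shortest edge path in $X$.

\subsection{Relators and diagrams}
An \emph{arc} of a van Kampen diagram is a maximal path whose inner vertices have degree $2$. It is \emph{exterior} if it lies in the boundary of the diagram, and \emph{interior} otherwise. We use two standard facts, which hold already under the $Gr'(1/6)$--condition.

\begin{lem}[{\cite[Lemmas 4.1 and 2.13]{Gru}; see also \cite{Oll}}]\label{l:vk}\
\begin{enumerate}
\item Every label-preserving map $\Gamma_i\to X$ is injective.
\item Every closed path in $X$ bounds a van Kampen diagram in which each face bears the label of a simple closed path of $\Gamma$, and each interior arc is a piece.
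\end{enumerate}
\end{lem}

A \emph{relator} is the image of a label-preserving map $\Gamma_i\to X$. A \emph{contour} is a simple closed path in a relator. Thus relators are finite subgraphs of $X$, and they are permuted by $G$.

In a diagram as in Lemma~\ref{l:vk}(2), the boundary $\partial\Pi$ of each face $\Pi$ is mapped to a contour. In particular, $\partial\Pi$ is a simple closed path. Every interior arc in $\partial\Pi$ is shorter than $|\partial\Pi|/24$.

\begin{lem}[Long paths determine relators]\label{l:unique}
Let $c$ be a contour in a relator $r$, and let $p$ be a subpath of $c$ with $|p|\geqslant|c|/24$. Then $r$ is the only relator containing $p$.
\end{lem}

\begin{proof}
Write $r=\varphi(\Gamma_i)$, and suppose that $p$ also lies in $r'=\varphi'(\Gamma_j)$. The path $\varphi^{-1}(p)$ is too long to be a piece in the simple closed path $\varphi^{-1}(c)$. Hence a label-preserving automorphism $\theta$ of $\Gamma$ takes it to $\varphi'^{-1}(p)$, and $\theta(\Gamma_i)=\Gamma_j$. The label-preserving maps $\varphi$ and $\varphi'\theta$ from the connected graph $\Gamma_i$ to $X$ agree at a vertex. Therefore they are equal, and $r=r'$.
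\end{proof}

\section{Geodesic quadrangles}\label{s:quad}

\subsection{Faces of a quadrangle}
The following lemma is an application of the curvature count used by Strebel \cite{Str} to classify geodesic triangles. Note that a geodesic subpath of a closed path $c$ has length at most $|c|/2$.

\begin{lem}\label{l:faces}
Let $P$ be a simple closed path in $X$ which is a concatenation of at most four geodesics, called sides. Let $D$ be a diagram for $P$ as in Lemma~\ref{l:vk}, and let $\Pi$ be a face with an edge in $\partial D$. Then:
\begin{enumerate}
\item $\partial\Pi$ contains at most $8$ interior arcs;
\item the edges of $\partial\Pi$ lying on a given side, if there are any, form a path.
\end{enumerate}
\end{lem}

\begin{proof}
As $P$ is simple, $D$ is a disc. Both claims are clear if $D$ has one face, so we assume that it has at least two. For a face $F$, let $e(F)$ and $i(F)$ be the numbers of its exterior and interior arcs, and put
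\[
\kappa(F)=6-2e(F)-i(F).
\]
Erase the vertices of degree $2$, and let $n_0,n_1,n_2$ be the numbers of remaining vertices, of arcs and of faces. We have $n_0-n_1+n_2=1$ and $3n_0\leqslant2n_1=\sum_F(2e(F)+i(F))$. Hence
\begin{equation}\label{e:GB}
\sum_F\kappa(F)=6n_2-2n_1\geqslant6 .
\end{equation}

Since $\partial F$ is simple, two exterior arcs of $F$ cannot be consecutive, so $i(F)\geqslant e(F)$. There are four kinds of faces.
\begin{itemize}
\item If $e(F)=0$, then $i(F)\geqslant25$ and $\kappa(F)<0$.
\item If $e(F)\geqslant2$, then $\kappa(F)\leqslant0$.
\item If $e(F)=1$ and the exterior arc lies in a side, then the interior arcs have total length at least $|\partial F|/2$. So $i(F)\geqslant13$ and $\kappa(F)\leqslant-9$.
\item If $e(F)=1$ and the exterior arc lies in no side, then $\kappa(F)\leqslant3$. We call such a face a \emph{corner face}.
\end{itemize}
The exterior arc of a corner face has an endpoint of a side in its interior. So there are at most four corner faces.

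(1) If $\Pi$ is a corner face, then \eqref{e:GB} gives $\kappa(\Pi)\geqslant6-9$, so $i(\Pi)\leqslant7$. Otherwise $\kappa(\Pi)\geqslant6-12$. This excludes $e(\Pi)=1$. Thus $e(\Pi)\geqslant2$ and $i(\Pi)\leqslant8$.

(2) Suppose that the claim fails for some side. This side then contains a nontrivial subpath $\tau$ which has no edge in $\partial\Pi$ and meets $\Pi$ exactly in its endpoints. Together with a subpath of $\partial\Pi$, it bounds a disc $D'\subseteq D$ not containing $\Pi$. The union $D''=D'\cup\Pi$ is a disc diagram with at least two faces. Its interior arcs are contained in interior arcs of $D$, and all exterior arcs of its faces other than $\Pi$ lie in the geodesic $\tau$. Applying the estimates above to $D''$, we get $\kappa(\Pi)\leqslant3$, and $\kappa(F)\leqslant0$ for all other faces. This contradicts \eqref{e:GB} for $D''$.
\end{proof}

\subsection{Bypassing an edge}
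Two geodesics are \emph{$k$--close} if their initial vertices are at distance at most $k$, and so are their terminal vertices.

\begin{prop}[Bypass]\label{p:bypass}
Let $k\geqslant0$ be an integer and let $\gamma,\gamma'$ be $k$--close geodesics. Let $e$ be an edge of $\gamma$ at distance at least $25k$ from both endpoints of $\gamma$. If $e$ does not lie on $\gamma'$, then there is a contour $c$ with subpaths $I\subseteq\gamma$ and $I'\subseteq\gamma'$ such that
\[
e\subseteq I,\qquad |I|\geqslant|c|/8,\qquad |I'|\geqslant|c|/8 .
\]
\end{prop}

\begin{proof}
Write $\gamma=\gamma^-e\,\gamma^+$. Let $\sigma$ be a geodesic from the terminal vertex of $\gamma$ to that of $\gamma'$, and let $\sigma'$ be a geodesic from the initial vertex of $\gamma'$ to that of $\gamma$. Both have length at most $k$ and are at distance at least $24k$ from $e$. None of the five paths
\[
\gamma^+,\quad\sigma,\quad(\gamma')^{-1},\quad\sigma',\quad\gamma^-
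\]
contains $e$, and their concatenation joins the endpoints of $e$.

Consider the paths joining these endpoints which are concatenations of at most one subpath of each of the five, in the given order. Let $Q$ be a shortest one. It is simple, since a repeated vertex would allow us to shorten it. Thus $P=eQ$ is a simple closed path. It has at most four geodesic sides: a subpath of $\gamma$ containing $e$, and subpaths of $\sigma$, $(\gamma')^{-1}$ and $\sigma'$.

Take a diagram for $P$ as in Lemma~\ref{l:vk}. Let $\Pi$ be its face containing the boundary edge $e$, and let $c$ be the corresponding contour. By Lemma~\ref{l:faces}(1), the interior arcs of $\Pi$ have total length at most $8|c|/24$. If $\Pi$ has an edge on a side coming from $\sigma$ or $\sigma'$, then $|c|\geqslant2\cdot24k$. So in every case these two sides account for at most $|c|/24$ edges of $\partial\Pi$.

By Lemma~\ref{l:faces}(2), the remaining edges form a path $I\subseteq\gamma$ containing $e$ and a possibly empty path $I'\subseteq\gamma'$. We have $|I|+|I'|\geqslant15|c|/24$. Each summand is at most $|c|/2$, and hence each is at least $|c|/8$.
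\end{proof}

\section{Midpoint measures}\label{s:mid}

In this section we prove Theorem~\ref{t:mid}. Edges of $X$ are regarded as unoriented.

\begin{de}\label{d:sets}
Let $x,y\in G$ and let $k\geqslant0$ be an integer.
\begin{itemize}
\item $\cG_k(x,y)$ is the set of geodesics starting at distance at most $k$ from $x$ and ending at distance at most $k$ from $y$.
\item A vertex $v$ is \emph{$k$--central} for $(x,y)$ if $|d(x,v)-d(v,y)|\leqslant2k+1$.
\item $E_k(x,y)$ is the set of edges lying on \emph{every} geodesic in $\cG_k(x,y)$.
\item $R_k(x,y)$ is the set of relators containing a contour $c$ which has a subpath $I$ with the following properties: $|I|\geqslant|c|/8$, the path $I$ contains a $k$--central vertex, and $I$ lies on \emph{some} geodesic in $\cG_k(x,y)$.
\item $A_k(x,y)=E_k(x,y)\sqcup R_k(x,y)$.
\end{itemize}
\end{de}

These sets depend $G$--equivariantly on $(x,y)$. Suppose that $d(x,x')\leqslant1$ and $d(y,y')\leqslant1$. Then $\cG_k(x',y')\subseteq\cG_{k+1}(x,y)$, and a $k$--central vertex for $(x',y')$ is $(k+1)$--central for $(x,y)$. Therefore
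\begin{equation}\label{e:nest}
R_k(x',y')\subseteq R_{k+1}(x,y),\qquad E_k(x',y')\supseteq E_{k+1}(x,y).
\end{equation}
This includes the case $(x',y')=(x,y)$.

\subsection{Estimates on $|A_k(x,y)|$}
Throughout this subsection we assume that
\begin{equation}\label{e:range}
n:=d(x,y)\geqslant200\qquad\text{and}\qquad0\leqslant k\leqslant n/200 .
\end{equation}
We fix a geodesic $\gamma_0$ from $x$ to $y$. It belongs to $\cG_k(x,y)$, and it is $k$--close to every element of this set.

\begin{lem}[Lower bound]\label{l:lower}
The set $A_k(x,y)$ is not empty.
\end{lem}

\begin{proof}
Let $v$ be the vertex of $\gamma_0$ at distance $\lfloor n/2\rfloor$ from $x$, and let $e$ be the edge of $\gamma_0$ following $v$. The vertex $v$ is $k$--central. The distance from $e$ to $x$ and to $y$ is at least $n/2-2\geqslant25k$.

If $e\notin E_k(x,y)$, then some $\gamma\in\cG_k(x,y)$ avoids $e$. Proposition~\ref{p:bypass} gives a contour $c$ with a subpath of length at least $|c|/8$ which lies on $\gamma_0$ and contains $v$. A relator containing $c$ belongs to $R_k(x,y)$.
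\end{proof}

\begin{lem}[Upper bound]\label{l:upper}
We have $|E_k(x,y)|\leqslant n$ and $|R_k(x,y)|\leqslant n^2$.
\end{lem}

\begin{proof}
All edges in $E_k(x,y)$ lie on $\gamma_0$, which gives the first bound. The geodesic $\gamma_0$ has at most $n^2$ nontrivial subpaths. So for the second bound it suffices to show that \emph{every $r\in R_k(x,y)$ is the only relator containing some nontrivial subpath of $\gamma_0$}.

Let $c\subseteq r$, $I\subseteq c$, $\gamma\in\cG_k(x,y)$ and a $k$--central vertex $v\in I$ be as in Definition~\ref{d:sets}. Put $m=\lceil|c|/24\rceil$. Since $|I|\geqslant|c|/8>3(m-1)$, we can choose a subpath $I_1\subseteq I$ of length exactly $3m-2$ which contains $v$. Let $J$ consist of the $m$ middle edges of $I_1$. By Lemma~\ref{l:unique},
\begin{equation}\label{e:only}
\text{a subpath of $I_1$ of length at least $m$ lies in no relator other than $r$.}
\end{equation}

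We first check that $J$ is far from the endpoints of $\gamma$. The distances from $v$ to these endpoints have sum at least $n-2k$ and differ by at most $4k+1$. So both are at least $L:=(n-6k-1)/2$. Let $t$ be the distance from a vertex of $J$ to an endpoint of $\gamma$. Since $I_1\subseteq\gamma$, we have $t\geqslant m-1$. Every vertex of $J$ is within $2m-1$ of $v$, so also $t\geqslant L-2m+1$. Adding twice the first inequality to the second, and using \eqref{e:range}, we obtain
\begin{equation}\label{e:far}
t\geqslant\frac{L-1}3=\frac{n-6k-3}6\geqslant25k .
\end{equation}

\noindent\emph{Case I: every edge of $J$ lies on $\gamma_0$.} Then $J$ is the required subpath, by \eqref{e:only}.\smallskip

\noindent\emph{Case II: some edge $e$ of $J$ does not lie on $\gamma_0$.} By \eqref{e:far}, Proposition~\ref{p:bypass} applies to $\gamma$, $\gamma_0$ and $e$. It gives a contour $c'$, in some relator $r'$, with subpaths $I_2\subseteq\gamma$ and $I_0\subseteq\gamma_0$ of length at least $|c'|/8$, where $e\subseteq I_2$. By Lemma~\ref{l:unique}, each of $I_2$ and $I_0$ lies in no relator other than $r'$. It remains to show that $r=r'$.

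If $I_2\subseteq I_1$, then $I_2\subseteq r$, and so $r=r'$. Otherwise, as $I_1$ and $I_2$ are subpaths of $\gamma$ sharing $e$, the path $I_2$ contains the part of $I_1$ running from $e$ (included) to one of the endpoints of $I_1$. This part has at least $m$ edges and lies in $r'$. Thus $r=r'$ by \eqref{e:only}.
\end{proof}

\subsection{Averaging}
For a finite nonempty set $A$, let $u_A$ be the uniform probability measure on $A$. For two such sets we have
\begin{equation}\label{e:unif}
\tfrac12\|u_A-u_B\|_1=1-\frac{|A\cap B|}{\max(|A|,|B|)}\leqslant\min\Big(1,\frac{|A\triangle B|}{|A|}\Big).
\end{equation}
By concavity of the logarithm, and since $3\log(3/2)>1$, we also have
\begin{equation}\label{e:log}
\min(1,2s)\leqslant3\log(1+s)\qquad\text{for }s\geqslant0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:mid}]
Let $Z$ be the disjoint union of the set of edges of $X$ and the set of relators. If $d(x,y)\geqslant400$, put
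\[
\nu(x,y)=\frac1K\sum_{k=1}^{K}u_{A_k(x,y)}\in\Prob(Z),\qquad\text{where }K=\Big\lfloor\frac{d(x,y)}{400}\Big\rfloor .
\]
This is well defined by Lemmas~\ref{l:lower} and~\ref{l:upper}. Each $z\in Z$ has a finite vertex set $z^{(0)}\subseteq G$, and we define
\[
\mu(x,y)=\sum_{z\in Z}\nu(x,y)(z)\,u_{z^{(0)}}\in\Prob(G).
\]
If $d(x,y)<400$, we let $\mu(x,y)=u_{\{x,y\}}$. The map $\mu$ is equivariant. Passing from $\nu$ to $\mu$ does not increase $\ell^1$--distances, so it is enough to prove the estimate for $\nu$.

Let $n=d(x,y)\geqslant1000$, $d(x,x')\leqslant1$ and $d(y,y')\leqslant1$. Write $K,A_k,E_k,R_k$ for the data of $(x,y)$, and $K',A'_k,E'_k,R'_k$ for those of $(x',y')$. We have $K+1\leqslant n/200$ and $K\leqslant(n-2)/200$. Hence \eqref{e:range} holds for all the sets used below. Since $|K-K'|\leqslant1$,
\begin{equation}\label{e:first}
\|\nu(x,y)-\nu(x',y')\|_1\leqslant\frac2K+\frac1K\sum_{k=1}^K\|u_{A_k}-u_{A'_k}\|_1 .
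\end{equation}

Put $a_k=1+|R_k|$ and $b_k=1+|E_k|$, and let $1\leqslant k\leqslant K$. By \eqref{e:nest}, both $R_k$ and $R'_k$ lie between $R_{k-1}$ and $R_{k+1}$. Likewise, both $E_k$ and $E'_k$ lie between $E_{k+1}$ and $E_{k-1}$. Hence
\[
|A_k\triangle A'_k|\leqslant(a_{k+1}-a_{k-1})+(b_{k-1}-b_{k+1}).
\]
The set $A_k$ is nonempty and contains $R_{k-1}$ and $E_{k+1}$. Therefore $|A_k|\geqslant a_{k-1}/2$ and $|A_k|\geqslant b_{k+1}/2$. Now \eqref{e:unif} and \eqref{e:log} give
\begin{align*}
\tfrac12\|u_{A_k}-u_{A'_k}\|_1
&\leqslant\min\Big(1,2\Big(\frac{a_{k+1}}{a_{k-1}}-1\Big)\Big)+\min\Big(1,2\Big(\frac{b_{k-1}}{b_{k+1}}-1\Big)\Big)\\
&\leqslant3\log\frac{a_{k+1}}{a_{k-1}}+3\log\frac{b_{k-1}}{b_{k+1}} .
\end{align*}
The sum over $k$ telescopes, and Lemma~\ref{l:upper} yields
\[
\sum_{k=1}^K\|u_{A_k}-u_{A'_k}\|_1\leqslant6\log(a_Ka_{K+1})+6\log(b_0b_1)\leqslant36\log(1+n).
\]
As $K\geqslant n/800$, the right-hand side of \eqref{e:first} is at most $800\cdot38\cdot\log(1+n)/n$. This proves the theorem.
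\end{proof}

\section{Main result: the Akemann--Ostrand property}\label{s:AO}

The passage from (S) to (AO) is well known; see \cite{HG} and \cite[Lemma 15.1.4]{BO}. It is usually stated for bi-exact groups, so we include the argument to make clear that exactness is not needed.

\begin{prop}\label{p:SAO}
Let $H$ be a countable group with property \textup{(S)}. There is a unital completely positive map
\[
\Phi\colon C^*_\lambda(H)\otimes_{\min}C^*_\rho(H)\to\mathbb B(\ell^2H)
\]
such that $\Phi(u\otimes v)-uv$ is compact for all $u\in C^*_\lambda(H)$ and $v\in C^*_\rho(H)$. In particular, $H$ has \textup{(AO)}.
\end{prop}

\begin{proof}
Let $\mu$ satisfy \eqref{e:S}. For $g\in H$ and $\eta\in\Prob(H)$, consider the unit vector
\[
\xi(g,\eta)=\sum_{h\in H}\eta(h)^{1/2}\,\delta_h\otimes\delta_{h^{-1}g}\in\ell^2H\otimes\ell^2H .
\]
Vectors with different $g$ are orthogonal, and $\|\xi(g,\eta)-\xi(g,\eta')\|^2\leqslant\|\eta-\eta'\|_1$. Thus $V\delta_g=\xi(g,\mu(g))$ defines an isometry. We put $\Phi(T)=V^*TV$.

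For $a,b\in H$, the operator $B=(\lambda(a)\otimes\rho(b))V-V\lambda(a)\rho(b)$ satisfies
\[
B\delta_g=\xi(agb^{-1},a\mu(g))-\xi(agb^{-1},\mu(agb^{-1})).
\]
The vectors $B\delta_g$ are pairwise orthogonal, and their norms tend to $0$ by \eqref{e:S}. So $B$ is compact, and so is $V^*B=\Phi(\lambda(a)\otimes\rho(b))-\lambda(a)\rho(b)$. The first claim follows by linearity and continuity. Composing $\Phi$ with the quotient map to the Calkin algebra gives (AO).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $\mu(g)=\mu(1,g)$, with $\mu(\cdot,\cdot)$ as in Theorem~\ref{t:mid}. Fix $a,b\in G$, and let $l$ be the larger of their word lengths. By equivariance,
\[
\|\mu(agb)-a\mu(g)\|_1=\|\mu(a^{-1},gb)-\mu(1,g)\|_1 .
\]
We can pass from $(1,g)$ to $(a^{-1},gb)$ in $l$ steps, each of which moves both coordinates by at most $1$. In every intermediate pair the two points are at distance at least $d(1,g)-2l$. By Theorem~\ref{t:mid}, the contribution of each step tends to $0$ as $d(1,g)\to\infty$. Balls in $G$ are finite, so \eqref{e:S} holds. Proposition~\ref{p:SAO} then gives (AO).
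\end{proof}

\section{Examples}\label{s:ex}

Examples 1 and 2 prove Theorem~\ref{t:nonexact}. They rely on the following result.

\begin{thm}[Osajda \cite{Osa}]\label{t:osajda}
Let $\lambda\in(0,1/6]$. Let $(\Theta_i)$ be finite connected graphs of uniformly bounded degree, with $\gi\Theta_i\to\infty$ and $\sup_i\di\Theta_i/\gi\Theta_i<\infty$. After passing to a subsequence, $\bigsqcup_i\Theta_i$ has a reduced labeling by a finite set such that no path in $\Theta_i$ without backtracking and of length at least $\lambda\gi\Theta_i$ has the same label as another path in $\bigsqcup_j\Theta_j$. The graphs $\Theta_i$ embed isometrically into the Cayley graph of the resulting group.
\end{thm}

Such a labeling satisfies the $Gr'(\lambda)$--condition.\medskip

\noindent{\bf Example 1.}
Let $(\Theta_i)$ be the Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LPS}, of a fixed degree. They form an expander family, and their girths and diameters are both comparable to the logarithm of the number of vertices. Apply Theorem~\ref{t:osajda} with $\lambda=1/24$, and let $G_1$ be the group obtained. By the Main Theorem, $G_1$ has (S) and (AO). Its Cayley graph contains an expander family isometrically. Hence $G_1$ does not embed coarsely into a Hilbert space, and it is not exact. This proves Theorem~\ref{t:nonexact}(1).\medskip

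\noindent{\bf Example 2.}
In \cite[Section 6]{Osa}, Osajda starts with regular graphs $\Theta_i$ of degree at least $3$, labeled as in Theorem~\ref{t:osajda} with $\lambda\leqslant1/24$. He replaces each of them by a suitable iterated $\mathbb Z/2$--homology cover $\widehat\Theta_i$, with the induced labeling. Building on the wall techniques of Wise and of Arzhantseva and Osajda \cite{ArOs}, he proves that $G_2=G(\bigsqcup_i\widehat\Theta_i)$ acts properly on a space with walls and does not have Property A. Thus $G_2$ has the Haagerup property and is not exact.

The Main Theorem applies to $G_2$. Indeed, the covers $\widehat\Theta_i\to\Theta_i$ are finite and regular, so two paths with the same projection differ by a label-preserving automorphism. Consequently, a piece in $\widehat\Theta_i$ without backtracking projects to a path in $\Theta_i$ whose label occurs elsewhere. Its length is therefore less than $\lambda\gi\Theta_i\leqslant\frac1{24}\gi\widehat\Theta_i$. So $G_2$ has (S) and (AO), which proves Theorem~\ref{t:nonexact}(2).\medskip

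\noindent{\bf Example 3.}
A classical $C'(\lambda)$--presentation corresponds to a disjoint union of cycles satisfying the $Gr'(\lambda)$--condition \cite{Gru}. By a theorem of Sledd \cite{Sl}, finitely generated classical $C'(1/6)$--groups have finite asymptotic dimension. Hence they are exact \cite{HR,Oz-exact}. Together with the Main Theorem, this improves the constant $1/33$ of \cite{Oy}.

\begin{cor}\label{c:classical}
Every finitely generated group with a possibly infinite classical $C'(1/24)$--presentation is bi-exact.
\end{cor}

\section{Discussion of the hypotheses}\label{s:disc}

\subsection{Finiteness of the graphs}
We used the finiteness of the graphs $\Gamma_i$ to replace a relator by the uniform measure on its vertices. This hypothesis cannot be omitted. Let $\Gamma$ be a Cayley graph of $H=F_2\times F_2$. Its label-preserving automorphisms act transitively on vertices, so there are no pieces, and $G(\Gamma)=H$.

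However, $H$ does not have (AO). Let $T$ consist of the free generators of the first factor and their inverses. The operator $\sum_{t\in T}\lambda(t)\rho(t)$ acts as multiplication by $4$ on $\ell^2(\{1\}\times F_2)$, so its essential norm is $4$. On the other hand, $\|\sum_{t\in T}\lambda(t)\otimes\rho(t)\|_{\min}=2\sqrt3$, by Fell absorption and Kesten's theorem.

\subsection{The small cancellation constant}
The value $1/24$ comes from two requirements. For a general $\lambda$, the count in Proposition~\ref{p:bypass} allows for eight interior arcs and the short sides, and leaves overlaps of length at least $(1/2-9\lambda)|c|$. The proof of Lemma~\ref{l:upper} needs overlaps which cannot be covered by three pieces. So we need $1/2-9\lambda\geqslant3\lambda$. We have not tried to optimise this, since Theorem~\ref{t:osajda} is available for arbitrarily small $\lambda$. We do not know whether the Main Theorem holds under the $Gr'(1/6)$--condition.

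\end{document}
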